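\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
}

\def\cqfd{{$\diamond$}}
\def\X{{\bf X}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\PP{{\mathbb{P}}}

\title{Existence of Rational Functions with Critical Points
of Prescribed Multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}

Hurwitz asked which collections of multiplicities allowed by the
Riemann--Hurwitz formula actually belong to a rational function.
In composite degree there are many exceptions.

We prove that there is an absolute constant $C$ such that every
exception, whatever its degree and its number of critical values,
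has one of two forms. Either all but $C$ of the multiplicities over
two of the critical values are divisible by one prime, or all but
$C$ of the multiplicities over three of them are divisible by $2$,
$3$ and $5$ respectively. Both forms occur.

The proof attaches explicit functions of small degree to a
$p$-adic covering of prime degree $p$.

\end{abstract}

\section{From functions to passports}

Here we state the main theorem, compare it with earlier results,
and collect the facts on plane graphs that are used later.

We write $\ell(X)$ for the number of parts of a partition $X$.
Parts equal to $1$ are not omitted; we call them {\em ones}.
The sum of a collection $Y$ of parts is denoted by $|Y|$.

\begin{definition}
A {\em passport} of degree $d$ is a list $\X=(X_1,\dots,X_k)$ of
partitions of $d$ such that $\sum (d-\ell(X_i))=2d-2$. It is
{\em realizable} if there are a rational function of degree $d$ and
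distinct points $w_1,\dots,w_k$ such that $X_i$ lists the
multiplicities of the preimages of $w_i$.
\end{definition}

Equivalently, there are permutations of cycle types $X_1,\dots,X_k$
with product $1$ that generate a transitive group.

Panov and Zvonkine~\cite{PZ} count meromorphic functions by means of
constellations, and give elementary proofs of closed formulas for
polynomials. For a general passport it is not even known when the
count is nonzero. This is the Hurwitz existence problem,
surveyed in~\cite{Pet}. Edmonds, Kulkarni and Stong~\cite{EKS} found
exceptions in every composite degree and conjectured that there are
none in prime degree. Their conjecture was recently proved by Song,
Wen and Zhang~\cite{SWZ}. In composite degree the answer is known for
special families, notably when one partition has at most two
parts~\cite{BP}, and by computer for three partitions of
$d\le 31$~\cite{Wang}. Zieve's conjecture predicts realizability
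when each $X_i$ has greatest common divisor $1$, apart from
passports of Euclidean type. It has been reduced to three
partitions~\cite{Liu} and is open.

For a prime $q$, let $N_q(X)$ be the number of parts of $X$ that are
not divisible by $q$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every passport that is
not realizable satisfies one of the following conditions.

{\rm (a)} $N_q(X_i)+N_q(X_j)\le C$ for some prime $q$ and some $i\ne j$.

{\rm (b)} $N_2(X_i)+N_3(X_j)+N_5(X_l)\le C$ for some distinct $i,j,l$.
\end{theorem}

\begin{example}
Neither condition can be dropped. A function with passport
$\bigl((q^m),(q^m),(2m-1,1^{qm-2m+1})\bigr)$ would be the $q$th power
of a function of degree $m$ with a point of multiplicity $2m-1$.
This is impossible for $m\ge2$.

Next, let $f$ have passport
$\bigl((2^{15+3x}),(3^{10+2x}),(5^{6+x},x)\bigr)$. The pull-back by $f$
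of the icosahedral covering $\pi$ of degree $60$ has at most one
branch point, so it is trivial. Thus $f=\pi\circ g$, where $g$ has at
most one critical point. Hence $\deg g=1$ and $x=5$.
\end{example}

Obstructions of this kind are well known; see~\cite{Pak} and the
references there. Theorem~\ref{main} says that nothing obstructs
realizability outside a bounded neighborhood of the places where a
cyclic or icosahedral covering can intervene. It applies to many
passports that Zieve's conjecture does not cover, as the second
part of the next statement shows. We assume $C\ge3$.

\begin{corollary}
{\rm (1)} A passport is realizable if each of its partitions, except
possibly one, has more than $C$ ones.

{\rm (2)} Let $x_1,\dots,x_n$ be positive integers with
$\sum(6-x_j)=12$. Suppose that for each $q\in\{2,3,5\}$ more than $C$
of them are not divisible by $q$. Then they are the numbers of sides
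of the faces of a connected trivalent plane graph (loops and multiple
edges are allowed).
\end{corollary}

\paragraph{Proof.} Conditions (a) and (b) fail in (1). They also fail
for the passport $\bigl((2^{3n-6}),(3^{2n-4}),(x_1,\dots,x_n)\bigr)$.
\cqfd

\bigskip

In theorems of Eberhard's type~\cite{DGMS} the graphs are
polyhedral, but the numbers of faces of one or two sizes are left
free. In (2) all of them are prescribed.

Our proof does not give a value of $C$. It does not in general decide
the passports that satisfy (a) or (b), and for these Zieve's conjecture
remains open. Source curves of positive genus are not considered.

\bigskip

A {\em dessin} is a connected graph on the sphere with black and
white vertices, in which every edge joins different colors. The
{\em degree of a face} is half its number of sides, and the
{\em degree of the dessin} is its number of edges. A passport with
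three partitions is realizable if and only if they list the degrees of
the black vertices, the white vertices and the faces of a dessin. The
three roles can be assigned in any order. Such a passport has $d+2$
parts in all.

To {\em splice} two dessins along edges $uv$ and $u'v'$, with $u,u'$
black, is to replace these edges by $uv'$ and $u'v$. If $u'v'$
separates two distinct faces, the result is a dessin. The faces on the
two sides of $uv$ merge with those on the two sides of $u'v'$, and
their degrees add. Reflecting one dessin, we can obtain either of the
two matchings of sides.

A dessin in which all faces but one have degree $1$ is called a
{\em weighted tree}. It is a tree whose edges have been replaced by
{\em bundles} of parallel edges. Its faces of degree $1$ are
{\em digons}, and the remaining face touches all the vertices.

\begin{theorem}[Boccara~\cite{Boc}, Zannier~\cite{Zan}]\label{tree}
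Let $Y,Z$ be partitions of $t$ with $n$ parts in all, and let $g$ be
the greatest common divisor of these parts. They are the black and
white degrees of a weighted tree if and only if $g(n-1)\le t$.
\end{theorem}

We call this inequality the {\em tree condition}.

Theorem~\ref{main} will be proved by studying a sequence of
counterexamples. The symbols $o$, $O$, $\Omega$ refer to a sequence,
and $x=\Omega(y)$ means $x\ge\varepsilon y$ for a fixed
$\varepsilon>0$. We pass to subsequences without notice.

\section{Gluing caps to a covering of prime degree}

The function constructed in~\cite{SWZ} has prime degree $p$. Its
reduction modulo $p$ consists of an inseparable center and of tails,
and it is lifted by a theorem of Wewers~\cite{Wew}. We start from the
same picture, but allow the tails to have poles. At each pole we
attach another function, which raises the degree. The gluing is done
directly, by rigid analytic patching.

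Fix a passport $\X=(X_1,X_2,X_3)$ of degree $d$.

\begin{definition}
A {\em cap over $i$} is a realizable passport with three partitions
and a marked part in the $i$th one, called the {\em node}. All its
other parts are taken from the corresponding partitions of $\X$.
\end{definition}

Choose several caps, of total degree $r$, that use disjoint sets of
parts of $\X$. Let $V_i$ be the list formed by the unused parts of
$X_i$ and by a negative entry $-e$ for each node $e$ over $i$. Each
list has sum $d-r$. A cap of degree $t$ uses $t+1$ parts and has one
node, so the three lists have $d-r+2$ entries in all.

\begin{definition}
Let $p$ be a prime and $v_1,\dots,v_n$ integers prime to $p$ with
sum~$p$. A {\em tail} for this list is a family of distinct points
$a_1,\dots,a_n\in\overline{\mathbb F}_p$ such that
\begin{equation}\label{moments}
\sum_j v_ja_j^m=0\qquad(0\le m\le n-2).
\end{equation}
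\end{definition}

Expanding at infinity, we see that a tail satisfies
$\sum v_j/(x-a_j)=c/\prod(x-a_j)$ with a constant $c\ne0$.

\begin{theorem}\label{glue}
If $p=d-r$ is a prime greater than $r$ and $V_1,V_2,V_3$ have tails,
then $\X$ is realizable.
\end{theorem}

We work over $\C_p$, which is isomorphic to $\C$ as a field, and use
two standard facts. First, a finite rigid analytic covering of $\PP^1$
is algebraic~\cite{FvdP}. Second, a rational function of degree less
than $p$ with critical values in $\{0,1,\infty\}$ has {\em good
reduction}, since its monodromy group has order prime to
$p$~\cite{Bec,SGA}. That is, in a suitable coordinate its reduction
has the same degree, and the preimages of $0,1,\infty$ have distinct
reductions. Consequently, over a closed disc that contains exactly one
of $0,1,\infty$, it is a disjoint union of coverings $w\mapsto w^e$.

For analytic functions on a circle $|y|=\rho$ we use the supremum
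norm, and write $f\sim g$ if $|f/g-1|<1$. A function $\varphi\sim y$ is an
automorphism of the circle. The first part of the next lemma is a
variant of a normal form of Brezner and Temkin~\cite{BT}.

\begin{lemma}\label{circle}
Consider functions on the circle $|y|=1$.

{\rm (1)} If $G\sim H\sim y^p$ and $G'\sim H'\sim\delta y^n$, where
$0<|\delta|<1$, then $H=\psi\circ G\circ\varphi$ for some
$\varphi,\psi\sim y$.

{\rm (2)} Gluing the discs $|y|\le1$ and $|y|\ge1$ of $\PP^1$ by an
automorphism $\psi\sim y$ gives $\PP^1$ again.
\end{lemma}

\paragraph{Proof.} (1) Put $\|v\|=\max(|v|,|v'/\delta|)$, $v=H-G$ and
$\varepsilon=\|v\|<1$. Separating the exponents divisible by $p$ from the
others, write
$$
G=A(y^p)+\delta B(y),\qquad v=a(y^p)+\delta b(y),
$$
where $A\sim y$, $|B|\le1$ and $|a|,|b|\le\varepsilon$. Let
$\alpha=a\circ A^{-1}$. Then $|v-\alpha(G)|\le\varepsilon|\delta|$, so
$v=\alpha(G)+G'\beta$ with $|\alpha|,|\beta|\le\varepsilon$. Put
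$\widetilde G=(y+\alpha)\circ G\circ(y+\beta)$. Taylor's formula gives
$|\widetilde G-G-v|\le\varepsilon^2$. Applied to the three factors of
$$
\widetilde G'=\bigl(1+\alpha'(G(y+\beta))\bigr)\,G'(y+\beta)\,(1+\beta'),
$$
it gives $|\widetilde G'-G'-v'|\le\varepsilon^2|\delta|$. So
$\|H-\widetilde G\|\le\varepsilon^2$. We iterate, and the compositions
converge.

(2) Write $\psi=y+\beta_++\beta_-$, where $\beta_+$ contains the positive
powers of $y$ and $\beta_-$ the others. Then $y+\beta_+$ is an
automorphism of the first disc, and $y-\beta_-$ of the second. These
changes of coordinates replace $\psi$ by a map within $|\psi-y|^2$ of
the identity. Iterating, we reach the identity. \cqfd

\paragraph{Proof of Theorem~\ref{glue}.} Let $V_i$ have $h_i+1$
entries. Then $h_i\ge1$ and $h_1+h_2+h_3=p-1$.

{\em The center.} Let $F$ be the polynomial with $F(0)=0$ and
$$
F'=\kappa\,x^{p-1-h_1}(1-x)^{p-1-h_2}
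$$
in which $x^p$ has coefficient $1$. Since $\binom{p-1-h_2}{h_1}$ is
prime to $p$, we have $|\kappa|=|p|$. Since $\deg F=p+h_3<2p$, we have
$F\equiv x^p \pmod p$.

For $i=1,2,3$ use the local coordinates $x$, $x-1$, $1/x$ on the source
and $t$, $t-F(1)$, $1/t$ on the target. In these coordinates, on the
circle of radius $\rho_i=|p|^{1/(2h_i)}$, we have $F\sim x^p$ and
$F'\sim\pm\kappa x^{p-1-h_i}$. Rescaling this circle and its image to
radius $1$ gives a function $H_i$ with
\begin{equation}\label{shape}
H_i\sim y^p,\qquad H_i'\sim\delta_iy^{p-1-h_i},\qquad
|\delta_i|=|p|^{1/2}.
\end{equation}
Let $U_0$ be the source with the three open discs of radii $\rho_i$
removed, and $T_0$ the target with the open discs of radii $\rho_i^p$
removed. The polynomial $F$ has degree $p$ on the disc
$|x|\le1/\rho_3$, and also on each of the two removed discs inside it.
So $F:U_0\to T_0$ is an unramified covering of degree $p$.

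{\em The tails.} Fix $i$ and put $h=h_i$. Lift a tail for $V_i$ to
integers $a_j$ of an unramified extension of ${\mathbb Q}_p$, and let
$g=\prod(x-a_j)^{v_j}$. Then
$$
g'/g=P(x)\Big/\prod(x-a_j),
$$
where $\deg P\le h$ and $P$ is congruent modulo $p$ to a constant
unit $c$. Put $R=|p|^{-1/(2h)}$. On $|x|\le R$ we have $|P-c|<1$, so $g$
has no critical points there other than the $a_j$.

Let $D_i$ be the disc $|t|\le R^p$ and $U_i=g^{-1}(D_i)$. This is the
disc $|x|\le R$ with one open disc $|x-a_j|<R^{-p/e}$ removed for each
entry $v_j=-e<0$. The covering $U_i\to D_i$ is ramified only over $0$,
with the positive $v_j$ as multiplicities. On the boundary of a removed
disc it has the form $w\mapsto w^e$, because a unit on a disc has an
$e$th root. On $|x|=R$ we have $g\sim x^p$ and $g'\sim cx^{p-1-h}$.
Substitute $x=\lambda y$, where $c\lambda^{-h}=\delta_i$, and divide by
$\lambda^p$. We obtain a function that satisfies~(\ref{shape}).

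{\em The gluing.} By Lemma~\ref{circle} we can glue each $D_i$ to $T_0$,
and the outer circle of $U_i$ to $U_0$, compatibly with the maps. The
target becomes $\PP^1$, and the $D_i$ become disjoint closed discs in it.
Place their centers at $0,1,\infty$.

Realize each cap as a covering of this $\PP^1$. If its node $e$ is over
$i$, the component over $D_i$ that contains the node is a disc mapped
by $w\mapsto w^e$. Remove the corresponding open disc, and glue the
remaining circle to the corresponding circle of $U_i$. We obtain a
connected finite covering of $\PP^1$ whose multiplicities over the three
points are $X_1,X_2,X_3$, and which is unramified elsewhere. It is
algebraic, and has genus $0$ by the Riemann--Hurwitz formula. \cqfd

\section{Existence of tails}

In this section all lists have sum $p$ and entries prime to $p$. By
Vandermonde's determinant, if some points of a solution
of~(\ref{moments}) coincide, then the $v_j$ in each class of equal
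points add up to a multiple of $p$.

The first criterion below is due to Henrio~\cite{Hen}. The idea of the
second comes from Bouw, Wewers and Zapponi~\cite{BWZ}.

\begin{lemma}\label{easy}
A list has a tail in each of the following cases.

{\rm (1)} No proper nonempty sublist has sum divisible by $p$.

{\rm (2)} After $p$ is subtracted from one entry, the positive entries
and the absolute values of the negative ones are two partitions of a
number $t<p$ that satisfy the tree condition.
\end{lemma}

\paragraph{Proof.} (1) With $a_n=0$ we have $n-2$ homogeneous equations
in $n-1$ unknowns. They have a nonzero solution, and its points are
distinct by the remark above.

(2) Theorem~\ref{tree} gives a function of degree $t$ whose zeros and
poles $a_j$ have the new entries as orders, and which takes the value
$1$ with multiplicity $n-1$ at some point. Choose a coordinate of good
reduction in which this point is $\infty$. Expanding the logarithmic
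derivative at $\infty$ and reducing modulo $p$ gives~(\ref{moments}).
\cqfd

\bigskip

If the negative entries have sum greater than $-p$, condition (1)
only says that no nonempty sublist has sum $0$. In particular it holds
when there are no negative entries. We now show that a single small
negative entry is almost always harmless.

\begin{proposition}\label{one}
Consider a sequence of lists $(x_1,\dots,x_\ell,-e)$ without tails, where
$x_j>0$, $e>0$, $\ell<p$ and $e=o(p)$. Then $e$ has a divisor $c$ with
one of the following properties.

{\rm (i)} All the $x_j$ but one are equal to $c$, and the sum of these
exceeds $e$.

{\rm (ii)} All but $o(\ell)$ of the $x_j$ are equal to $c$, and
$c\ell\ge(1-o(1))p$. If $c$ is bounded, only $O(1)$ of the $x_j$ are not
divisible by $c$.
\end{proposition}

The proof begins with a count like that of complex differentials with
given residues~\cite{GT}. Its third step is modeled on an inequality of
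Davidson and of Blackwell and Freedman for return
probabilities~\cite{BF,Dav}.

\paragraph{Proof.} {\em Step 1: degenerate solutions.} Put the point of
weight $-e$ at $0$. Then~(\ref{moments}) is a system of degrees
$1,\dots,\ell-1$ in $\PP^{\ell-1}$. As there is no tail and
$\sum x_j<2p$, its solutions correspond to the sets $T$ of indices with
$\sum_Tx_j=e$: we have $a_j=0$ on $T$ and $a_j=1$ on the complement $S$.

Let $T$ and $S$ have $t$ and $s$ elements. Near such a solution write
$a_j=w_j$ on $T$ and $a_j=1+z_j$ on $S$, with one $z_j$ set to $0$. The
equations are $\sum x_jP(a_j)=0$ for all polynomials $P$ of degree less
than $\ell$ with $P(0)=0$. By Hermite interpolation for $P'$, we can
prescribe the coefficients of $w,\dots,w^t$ in $P(w)$ and of
$z,\dots,z^{s-1}$ in $P(1+z)$. The value $P(1)$ plays no role, since
$\sum_Sx_j=p$. Give weight $s$ to the $w_j$ and weight $t+1$ to the $z_j$.
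We obtain equations whose terms of lowest weight are
$$
\sum_Tx_jw_j^m\quad(1\le m\le t),\qquad
\sum_Sx_jz_j^m\quad(1\le m\le s-1).
$$
By Vandermonde's determinant these forms vanish together only at the
origin. So the solution has multiplicity at most $t!\,(s-1)!$, and
B\'ezout's theorem gives
$$
\Sigma:=\sum_T\binom{\ell-1}{\#T}^{-1}\ge1 .
$$

{\em Step 2: random orderings.} An ordering of a collection of positive
integers {\em hits} $s$ if one of its initial segments has sum $s$.
Otherwise it {\em misses} $s$. For a uniformly random ordering let
$u(s)$ and $\mu(s)=1-u(s)$ be the probabilities of these events.

Suppose the total exceeds $e$. If an ordering hits $e$ and the two
entries on either side of the hit differ, exchanging them gives an
ordering that misses $e$. This map is at most two-to-one. So with
probability at least $1-3\mu(e)$ there is a hit and these two entries are
equal. Given the set of entries before the hit, the two entries are
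independent and uniform in this set and in its complement. It follows
that some value $c$ has frequency at least $1-6\mu(e)$ in both sets, and
hence in the collection.

Let $u_j$ be the probability of hitting $e$ for the $x$'s with $x_j$
deleted. If some $x_j$ exceeds $e$, then $u_j=\Sigma$, so $u_j=1$. The
other entries have total greater than $e$, since $x_j\ne p$. So they are
all equal to a divisor of $e$, and (i) holds.

Now let all $x_j\le e$. Since $\sum x_ju_j=p\Sigma$, some $u_j$ is at
least $p/(p+e)$. Delete this $x_j$ for the rest of the proof. Then
$\mu(e)\le e/p$, and all but $o(\ell)$ entries have one value $c$.

{\em Step 3: the sums that are usually hit.} Move the initial segment
of sum $t$ to the end. This gives, for $s+t$ at most the total,
\begin{equation}\label{rot}
\Pr(\mbox{hit }t,\mbox{ miss }s+t)=
\Pr(\mbox{a final segment has sum }t,\mbox{ miss }s).
\end{equation}
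Hence $|\mu(s+t)-\mu(s)|\le\mu(t)$. Fix $0<\eta<1/18$, and let $E$ be the
largest multiple of $e$ not exceeding $\eta p$. Then $\mu(E)\le\eta$.

Put each entry independently into one of three sets $A_1,A_2,A_3$ with
equal probabilities, and order each set at random. All entries are
$o(p)$, so with probability $1-o(1)$ each set has sum greater than $E$.
Let $0\le s\le E$. Concatenating $A_2$, $A_3$ and the reverse of $A_1$
gives a uniform ordering. So by~(\ref{rot}) the probability that $A_1$
hits $s$ and $A_2$ misses $E-s$ is at most $\eta+o(1)$. The same bound
holds for $A_2$ hitting $E-s$ and $A_3$ missing $s$. Therefore
$$
\Pr(A_1\mbox{ hits }s,\ A_3\mbox{ misses }s)\le2\eta+o(1).
$$
Let $f(A)$ be the probability that a random ordering of the set $A$ hits
$s$. Expand $f(A_1)$ in products of the centered and normalized
indicators of the events $j\in A_1$, with coefficients $f_J$. The events
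$j\in A_1$ and $j\in A_3$ have correlation $-1/2$. Hence, with $u=u(s)$,
$$
\Pr(A_1\mbox{ and }A_3\mbox{ hit }s)=\sum_J(-1/2)^{\#J}f_J^2
\le u^2+\tfrac14u(1-u)+o(1).
$$
Thus $\frac34u(1-u)\le2\eta+o(1)$, uniformly in $s$. So for each $s\le E$
either $u(s)\le6\eta$ or $\mu(s)\le6\eta$. The $s$ of the second kind are
closed under sums and differences within $[0,E]$. The least positive one
is $c$, since the first entry is $c$ with probability $1-o(1)$. So they
are exactly the multiples of $c$. In particular $c$ divides $e$.

{\em Step 4: counting the hits.} Generate the ordering by giving the
entries independent uniform arrival times in $[0,1]$. The sum at time
$\tau$ is $(\tau+o(1))p$ in probability. So
$$
(\eta+o(1))\ell=\sum_{s\le E}u(s)\ge(1-6\eta)E/c .
$$
As $\eta$ is arbitrarily small, $c\ell\ge(1-o(1))p$.

Finally, let $c$ be constant and let some nonzero class modulo $c$
contain unboundedly many entries. The number of these present at a fixed
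time $0<\tau<1$ is binomial, hence asymptotically uniform modulo $c$. So
the sum at that time lies in any given class with probability at most
$\frac12+o(1)$. Summing over the arrivals, we get
$$
(\tfrac12-o(1))\,\eta\ell\le\sum_{s\le E,\ c\,\nmid\,s}u(s)\le6\eta^2p,
$$
which is false for small $\eta$. \cqfd

\section{Dessins with few vertices}

When two partitions have very few parts, there may be no prime $p$ to
which Theorem~\ref{glue} applies. This is the regime of large
multiplicities, and we treat it by a direct construction.

\begin{theorem}\label{few}
Let $(X_1,X_2,X_3)$ be a passport with $\ell(X_2)+\ell(X_3)\le d/400$.
If $X_2,X_3$ satisfy the tree condition, for instance if their parts have
no common divisor, then the passport is realizable.
\end{theorem}

The $n$ parts of $X_2$ and $X_3$ will be the vertices. The {\em load}
of a face is its degree minus $1$, so the loads add up to $n-2$.

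Call a part {\em light} if it is less than $100$, and {\em heavy}
otherwise. Assign each light part to a heavy part of the other color, so
that a part $x$ receives $t_x\le x/200$ of them. This is possible because
$d/200-n\ge n$. Subtracting from $x$ the parts assigned to it leaves a
{\em reduced weight} $\bar x\ge100\max(1,t_x)$. Divide the heavy parts
into minimal sets in which the black and the white reduced weights have
equal sums. Such a set, together with its light parts, is a {\em group}.

\begin{lemma}\label{group}
Let a group have $N$ parts. Let $u_1,\dots,u_f\ge0$ be integers with sum
$N-2$, at most four of which are zero. Then the group is the set of
vertex degrees of a dessin with distinct faces $F_1,\dots,F_f$ of loads
$u_1,\dots,u_f$, in which each $F_i$ shares an edge with $F_{i+1}$.
\end{lemma}

\paragraph{Proof.} Lay out the black and the white reduced weights as
two subdivisions of one segment. By minimality they have no common
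interior point. Each interval of their common refinement, of length $w$,
prescribes a bundle of $w$ edges. Each bundle after the first joins an
end of the previous bundle to a new vertex.

Call a bundle {\em short} if $w<10$. Two consecutive intervals always
cover a whole part. So a short bundle is neither first nor last, and its
two neighbors have more than $90$ edges each.

At a heavy vertex $x$ at most two bundles have $w<100$. Hence the sum of
$\lfloor w/30\rfloor$ over its bundles is at least
$(\bar x-58)/60>t_x-1$. We can therefore distribute the light parts of
each $x$ among its bundles so that a bundle receives at most $w/15$ light
parts in all.

Draw the first bundle and take one of its digons as the {\em current
face} $F_1$. Then draw its light vertices, the second bundle, its light
vertices, and so on, always inside the current face. A light vertex is
joined by all its edges to the heavy vertex to which it is assigned.
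Each new vertex raises the current load by $1$. Whenever the current
face $F_i$, $i<f$, has reached the load $u_i$, cross an edge of the last
bundle into a new digon, which becomes $F_{i+1}$. At a given bundle we
cross at most $w/15+5$ times, so there are enough digons unless the
bundle is short.

Suppose we would have to cross $j$ times, $1\le j\le5$, at a short
bundle $x_2x_3$ lying between the bundles $x_1x_2$ and $x_3x_4$. Take $j$
edges away from each of these two neighbors in advance; they still have
enough digons. Add $j$ edges to $x_2x_3$ and create a bundle $x_4x_1$ of
$j$ edges. The vertex degrees do not change. When $x_2x_3$ is due, choose
an edge $x_1x_2$ of the current face through which we did not enter it,
and draw the whole path $x_2x_3x_4x_1$ alongside this edge. The current
load grows by $1$, and a quadrilateral of load $1$ appears. Crossing the
$j$ edges $x_4x_1$ takes us into this quadrilateral, and we continue from
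there. \cqfd

\paragraph{Proof of Theorem~\ref{few}.} By the lemma with $f=1$, each
group satisfies the tree condition. The union of two collections that
satisfy it also does, unless they have the same greatest common divisor
and equality holds for both. If this happened for some union of groups
and each of the remaining groups, then $X_2,X_3$ would violate the tree
condition. So we can order the groups $Q_1,Q_2,\dots$ so that every union
$Q_1\cup\dots\cup Q_j$ satisfies it.

We prove by induction on $j$ that this union realizes any loads
$u_1,u_2\ge0$, $u_3,\dots,u_f\ge1$ with the right sum, in such a way that
$F_1$ and $F_2$ share an edge. For $j=1$ this is the lemma. Let $j>1$.

If only one load is positive, take a weighted tree. A group with $N$
parts has degree at least $25N$, so some bundle has at least $25$ edges.
It provides the required pair of adjacent faces.

Otherwise assume $u_1\le u_2$ and let $Q_j$ have $N$ parts. Take one
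unit from each of the first two positive loads, and then $N-2$ more units
from the beginning of the list. Let $u_{i-1},u_i$ be the last two loads
affected, and $a,b\ge1$ the amounts taken from them. All earlier loads are
exhausted. Realize $Q_j$ with the loads
$u_1,\dots,u_{i-2},a-1,b-1$ by the lemma. Realize the previous groups with
the loads $u_{i-1}-a,u_i-b,u_{i+1},\dots,u_f$ by induction. Splice the two
dessins along the edges between their faces $F_{i-1}$ and $F_i$. The
merged faces have loads $u_{i-1}$ and $u_i$, and $F_1,F_2$ share an edge.
\cqfd

\section{Merging critical values}

Suppose that Theorem~\ref{main} is false. Then there is a sequence of
passports that are not realizable, in which the least of the sums in (a)
and (b) tends to infinity. Clearly $k\ge3$ and $d\to\infty$. In this
section we reduce to $k=3$.

\begin{definition}
A sequence of passports is {\em mixed} if the sums in (b), and the sums in
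(a) for each fixed prime $q$, tend to infinity.
\end{definition}

\begin{proposition}\label{reduce}
If Theorem~\ref{main} is false, there is a mixed sequence of passports
$(X_1,X_2,X_3)$, none of them realizable, in which at least two
partitions have $\Omega(d)$ parts.
\end{proposition}

We use the merging operation of~\cite[Lemma~4.2]{EKS}, with some
components prescribed as in~\cite{Liu}. Let $X,X'$ be partitions of $d$
with $t=\ell(X)+\ell(X')-d\ge1$. There is a bipartite forest with these
degrees. Indeed, a bipartite graph with these degrees that has a cycle is
disconnected, and exchanging the ends of an edge of the cycle and an edge
of another component reduces the number of components. The forest has $t$
trees. The rotations of edges around the black and the white vertices
have types $X$ and $X'$, and their product has one cycle for each tree.

Replacing $X,X'$ by the type of this product gives a new passport. If it
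is realizable, so is the old one. Moreover, we can {\em keep} in the merged
partition any collection of fewer than $t$ parts of $X$ whose sum is at
most the number of ones of $X'$. It suffices to make these parts into
stars and to build a forest on the rest.

\paragraph{Proof of Proposition~\ref{reduce}.} Choose integers
$M\to\infty$ such that all the sums in (a) and (b) are at least $3M^4$.
For each $i$ and each prime $q\le M$ with $N_q(X_i)\ge M^4$, mark the $M$
smallest parts of $X_i$ not divisible by $q$. The marked parts of $X_i$ add
up to at most $d/M^2$, and the marked parts alone make the sequence mixed.
So mixedness is preserved by any number of mergings that keep the marked
parts of one of the two partitions and forget the marks of the other.

Put $v_i=d-\ell(X_i)$, and number the partitions so that
$v_1\ge\dots\ge v_k$. If $X_i$ has $\omega_i$ ones, then
\begin{equation}\label{ones}
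\sum_{x\in X_i,\ x\ge3}(x-2)=\omega_i+2v_i-d .
\end{equation}
As long as $k\ge5$, merge $X_{k-1}$ with $X_k$. Here $t\ge d/5$ and
$\omega_k\ge d/5$, so we can keep the marked parts of $X_{k-1}$. The same
works for $k=4$ if $d/2-v_4=\Omega(d)$, since then $t$ and $\omega_4$ are
$\Omega(d)$.

There remains the case where $k=4$ and all $v_i=d/2+o(d)$. Each partition
then has $\Omega(d)$ parts equal to $1$ or $2$. So a merging of $X_3$ and
$X_4$ gives a mixed sequence as soon as $N_2\to\infty$ for two of the three
resulting partitions. We may thus assume that $N_2$ is bounded for one of
$X_1,X_2$, and so tends to infinity for the other three partitions. We
have $t=d-v_3-v_4\ge1$, and $\omega_4\to\infty$ by~(\ref{ones}).

If $t$ is bounded, then $2v_3-d\le t$ gives $\omega_3\to\infty$. Keeping
$t-1$ ones, we get the partition $(d-t+1,1^{t-1})$. The parts of $X_1$ and
$X_2$ have no common divisor, so Theorem~\ref{tree} realizes the new
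passport, a contradiction. Hence $t\to\infty$. If $\omega_3\to\infty$, we
keep unboundedly many ones. If $\omega_3$ is bounded, then~(\ref{ones}) and
$2v_3-d\le d-2v_4\le\omega_4$ show that the odd parts of $X_3$ have sum
$O(\omega_4)$. So we can keep unboundedly many of them.

We now have a mixed sequence with $k=3$. Suppose two of its partitions
have $o(d)$ parts. Then we are not in the last case, and every merged
partition has $\Omega(d)$ parts. So these two belong to the original
passport, and their parts have no common divisor. This contradicts
Theorem~\ref{few}. \cqfd

\section{Construction of caps}

Fix a sequence as in Proposition~\ref{reduce} and put
$\ell_i=\ell(X_i)$. We will realize some of its passports, and this
contradiction will prove Theorem~\ref{main}.

With one exception, we do so by finding caps of total degree $r=o(d)$ to
which Theorem~\ref{glue} applies. We use the prime number theorem for
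progressions: if $x$ is prime to a fixed $m$, there are unboundedly many
primes $p\equiv x\pmod m$ with $0<x-p=o(x)$. At most three parts exceed
$d/2$, and we always take $p$ different from them. Then the entries of the
lists $V_i$ are prime to $p$.

\subsection{The type of a sequence}

We may assume that, for every $a$, the parts of $X_i$ equal to $a$ add up
to $(\theta_i(a)+o(1))d$. Then $\ell_i/d\to\sum_a\theta_i(a)/a$. Let $a_i$
be the least $a$ with $\theta_i(a)>0$, or $\infty$ if there is none. At
most one $a_i$ is infinite, and $\sum1/a_i\ge1$ because $\sum\ell_i=d+2$.

Call the sequence {\em flat} if $(a_1,a_2,a_3)$ is $(3,3,3)$, $(2,4,4)$ or
$(2,3,6)$ up to order. In this case $\theta_i(a_i)=1$. Let $s$ be the sum,
over all $i$, of the parts of $X_i$ different from $a_i$. Then $s=o(d)$,
and $s\to\infty$ by mixedness. The identity
$$
\sum_i\sum_{x\in X_i}(1-x/a_i)=2
$$
shows that there are $\Omega(s)$ parts with $x<a_i$. So in some $X_i$ a
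value less than $a_i$ occurs $\Omega(s)$ times. Replace this $a_i$ by that
value and call the resulting triple $(b_1,b_2,b_3)$. If the sequence is not
flat, put $s=d$ and $b_i=a_i$.

We call $(b_1,b_2,b_3)$ the {\em type}. After renumbering, either
$b_1=1$, or the type is $(2,2,c)$ with $2\le c\le\infty$, or it is
$(2,3,c)$ with $c=3,4,5$.

A quantity is {\em small} if it is $o(s)$. Each finite $b_i$ occurs
$\Omega(s)$ times in $X_i$, so caps of small degree never exhaust these
parts. If a fixed residue class contains unboundedly many parts of $X_i$,
then it contains any fixed number of small ones.

\begin{lemma}\label{node}
Suppose that $a_i<\infty$, that there is exactly one node $e=o(d)$ over
$i$, and that $\Omega(s)$ parts $b_i$ are unused. If $V_i$ has no tail, then
$a_i=b_i$, and this number divides $e$ and all but $O(1)$ unused parts of
$X_i$. If moreover $a_i=1$, at most one unused part exceeds $1$.
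\end{lemma}

\paragraph{Proof.} Each list has at least two entries, so $V_i$ has
fewer than $p$, and Proposition~\ref{one} applies. There $c=a_i$, because
$\Omega(d)$ parts $a_i$ are unused. If $b_i<a_i$, the unused parts $b_i$ are
not divisible by $c$, which contradicts both (i) and (ii). If $c=1$, then
(ii) would give $\ell_i=d-o(d)$, which is excluded. \cqfd

\bigskip

Draw a cap over $i$ so that the $i$th partition lists the faces. A
{\em bridge} is an edge that has the node on both sides.

\begin{lemma}\label{enlarge}
Let $B$ be a fixed dessin with at least two faces, all of whose parts,
except possibly one face, are equal to the corresponding $b_j$. Put
$m=24\deg B$. The degree of a cap over $i$ with a bridge can be raised by
any positive multiple of $m$ that is $o(d)$, using only parts $a_j$ and
boundedly many parts $b_j\ne a_j$. If all faces of $B$ have degree $a_i$,
the node does not change modulo $a_i$.
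\end{lemma}

\paragraph{Proof.} Splice the bridge with an edge of $B$ that separates
two faces, one of them being the exceptional face if there is one. The node
absorbs both faces, and the new edges are bridges. If the sequence is not
flat, we simply repeat this.

In the flat case, the sphere with points of orders $a_1,a_2,a_3$ is the
quotient of an elliptic curve by a group of rotations. All points with
nontrivial stabilizer are $6$-torsion points. So multiplication by
$n=1-6u$ descends to a Latt\`es map of degree $n^2$ that fixes the three
points with multiplicity $1$, all their other preimages having
multiplicities $a_j$. Composing the function of $B$ with this map gives a
dessin of degree $n^2\deg B$, whose parts are those of $B$ and copies of the
$a_j$. We splice in $24$ such dessins. Now $n^2=1+24\cdot u(3u-1)/2$, and by
Cauchy's polygonal number theorem every nonnegative integer is a sum of five
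numbers $u(3u-1)/2$. So we obtain every positive multiple of $m$. \cqfd

\bigskip

Thus, if some cap has a bridge and $d-r$ is prime to $m$, we can make
$d-r$ prime.

\subsection{The case $b_1=1$}

Let $b$ be a finite number among $b_2,b_3$. By mixedness the parts of
$X_2$ and $X_3$ have no common divisor. So $X_1$ has at least two parts
greater than $1$, since otherwise Theorem~\ref{tree} realizes the passport.

In the flat case $1/b_2+1/b_3<1$. Let $B$ be a weighted tree of degree
${\rm lcm}(b_2,b_3)$ with vertex degrees $b_2$ and $b_3$. It exists by
Theorem~\ref{tree} and has at least two faces. Put $m=24\deg B$. In the
other case put $m=b$.

The classes modulo $m$ that contain unboundedly many parts of $X_2$ or of
$X_3$ generate $\Z/m\Z$. Set aside $3m$ small parts of each of these kinds.
We call them the {\em stock}. It allows us to adjust a sum modulo $m$ three
times.

For $y\in X_2$, the function $w\mapsto w^y$ is a cap over $3$ with node $y$.
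It uses the part $y$ and $y$ ones of $X_1$. In the same way $z\in X_3$ gives
a cap over $2$. We will use these caps for all the parts in two collections
$Y\subset X_2$ and $Z\subset X_3$ of small sum.

Let $L$ be the largest part of a partition and $R$ the sum of its other
parts greater than $1$. Call the partition
\begin{itemize}
\item {\em fine} if $L=o(d)$;
\item {\em full} if $L=d-o(d)$;
\item {\em thick} if $L$ and $R$ are $\Omega(d)$;
\item {\em thin} if $R=o(d)$, while $L$ and the number of ones are
$\Omega(d)$.
\end{itemize}
At most one partition is full, and in the flat case all are fine. If exactly
one is thin, we take it as $X_1$. Up to renumbering there are then three
possibilities.

\paragraph{1. Both $X_2$ and $X_3$ are fine.} Assume $b=b_2$. For a
collection $G$ of parts of $X_2$ and $X_3$, its {\em imbalance} is
$|G\cap X_2|-|G\cap X_3|$ and its {\em surplus} is $\sum_{x\in G}(x-2)$.

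Fix a sufficiently small $\gamma>0$. We first choose disjoint collections
$G_+$ and $G_-$ with imbalances $+1$ and $-1$, sums $O(\gamma s)$ and
surpluses $\Omega(\gamma s)$. To form each of them, take parts of sum
$\gamma s+o(s)$ from both partitions. In the flat case take copies of $b_2$
and $b_3$. Otherwise take the largest available parts; the surplus is then
$\Omega(\gamma d)$, because $\ell_2+\ell_3=d-\Omega(d)$. Arrange that the sum
taken from $X_2$ is the lesser one, by a small amount that exceeds the sum of
the stock plus $1$. Correct the imbalance modulo $b$ from the stock, and then
exactly by adding parts $b$.

Let $t$ be the sum of the parts of $X_2$ in $G_+\cup G_-$. Choose $Y$ and $Z$
from the stock so that $d-t-|Y|-|Z|$ is prime to $m$. If the sequence is not
flat, add parts $b$ to $Y$ until this number is prime.

Whenever a nonempty subcollection of $Y$ has the same sum as some unused
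parts of $X_3$, move both into $G_+$. Do the same for $Z$ and $X_2$. This
preserves $t+|Y|+|Z|$ and the imbalances, and the total change of the surplus
is small. At the end $V_2$ and $V_3$ have no nonempty sublist of sum $0$.

Balance each of $G_\pm$ by an auxiliary part $1$. The greatest common divisor
is then $1$ and the surplus is positive, so the tree condition holds. Take the
two weighted trees, delete their auxiliary leaves, and join the two loose
edges. We obtain a cap over $1$ of degree $t$ with a bridge, which uses only
ones from $X_1$. In the flat case enlarge it by Lemma~\ref{enlarge} until
$d-r$ is prime. This only removes entries from $V_2$ and $V_3$.

All this works for each fixed $\gamma$ and large $d$, hence also when
$\gamma\to0$ slowly. Then $r=o(d)$. The lists $V_2$ and $V_3$ have tails by
Lemma~\ref{easy}(1). The list $V_1$ has one by Lemma~\ref{node}, since either
$a_1\ne b_1$, or $a_1=1$ and two unused parts exceed $1$.

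\paragraph{2. Either $X_3$ is thick, or $X_3$ is full and $X_2$ is fine.}
Let $L$ be the largest part of $X_3$. Choose boundedly many small parts of
$X_2$ and $X_3$, outside the stock, with no common divisor. Put those of $X_2$
into $Y$, and leave those of $X_3$ unused. If $X_3$ is full, also put into $Y$
parts greater than $1$ whose sum is $o(d)$ and at least $2(d-L)+2$. They exist
because $X_2$ is fine and $d-\ell_2\ge\ell_1-2$.

Using the stock and parts $b$, complete $Y$ and $Z$ so that $p=d-|Y|-|Z|$ is
prime. Whenever a nonempty subcollection of $Z$ has the same sum as some
unused parts of $X_2$, remove it from $Z$ and add these parts to $Y$. At the
end $V_1$ and $V_2$ have tails by Lemma~\ref{easy}(1).

In $V_3$ replace $L$ by $L-p$. The entries have no common divisor. If $X_3$ is
thick, then $L-p<0$ and the positive entries have sum $t=p+|Y|-L<p$. There are
$t-\Omega(d)$ positive entries and $o(d)$ negative ones. If $X_3$ is full, then
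$L-p>0$ and $t=|Y|<p$, and the number of entries is at most
$d-L+1+\ell(Y)\le t$. In both cases Lemma~\ref{easy}(2) applies.

\paragraph{3. Both $X_1$ and $X_2$ are thin.} Here we draw the dessin
directly, with $X_1$ black and $X_2$ white. Let $u$ and $v$ be the black and
white vertices of largest degree. Lay out the parts of $X_3$ greater than $1$
as consecutive intervals. Their total length is at least
$d-\ell_3=\Omega(d)$.

Take all white parts greater than $1$ other than $v$, and add one or two ones,
so that their sum $t$ is not an endpoint of an interval. Cutting the intervals
at $t$ gives a second partition of $t$. The two partitions have no common
divisor and $n\le t+1$ parts in all. Apply Theorem~\ref{tree} with the roles
permuted. It gives a dessin with these white vertices and these faces, whose
black vertices are leaves except for one vertex $u'$ that touches all the
faces. In the same way, starting from the other end of the intervals, we place
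the black parts greater than $1$ other than $u$ in a dessin with a white
vertex $v'$ that touches all the faces. Both dessins have degree $o(d)$.

Remove from the passport all that has been used, subtracting $\deg u'$ from
$\deg u$ and $\deg v'$ from $\deg v$. Counting parts, we see that what remains
is a passport in which all vertices other than $u$ and $v$ are leaves. Realize
it by a bundle $uv$ with one edge for each face, and distribute the leaves
among the faces. Every face touches $u$ and $v$. Insert the two small dessins
into the faces that were cut, identifying $u'$ with $u$ and $v'$ with $v$, so
that the pieces of each cut face merge. This realizes the passport.

\subsection{The type $(2,2,c)$}

We draw $X_1$ black, $X_2$ white and $X_3$ as faces. Vertices of degree $2$
are not mentioned, so edges become paths, and a loop of length $2z$ bounds a
face of degree $z$. By mixedness we may assume $N_2(X_2)\to\infty$. If $c=2$,
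we number the partitions so that also $N_2(X_3)\to\infty$.

\begin{lemma}\label{parity}
Given an odd part $y$ of $X_2$, an odd part of $X_3$ and $3y$ further parts of
$X_3$, there is a cap over $1$ with odd degree and odd node that uses only
$y$, some of these parts of $X_3$, and parts $2$ of $X_1$ and $X_2$.
\end{lemma}

\paragraph{Proof.} Write $y=2j+1$. We need a dessin with a white vertex $v$
of degree $y$, a black vertex $u$ of odd degree, and all other vertices of
degree $2$. Its degree is then odd.

Suppose a face of degree $|l-z|>0$ touches $v$. Drawing in it a loop at $v$
that encloses a face of degree $\min(l,z)$, we get faces of degrees $l$ and
$z$. Both touch $v$, and $\deg v$ grows by $2$. So we may replace two unequal
faces by their difference and $y$ by $y-2$, provided the new face touches $v$.
For $y=1$, a single odd face is realized by a path from $u$ to $v$.

If $j$ of the given faces are even, start from the odd one and take
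differences with them in turn. The differences are odd, hence nonzero, and we
are done. Otherwise at least $2y$ faces are odd. If the least odd value $z$
occurs $y$ times, join $u$ to $v$ by $y$ paths of length $z$.

In the remaining case there are odd faces $z_0<z_1\le\dots\le z_{j+1}$. The
differences $l_0=z_0$, $l_i=z_i-l_{i-1}$ satisfy $0<l_i<z_i$ for $i\ge1$. If
$j$ is even, $l_j$ is odd and we are done. If $j$ is odd, we must realize the
three odd faces $l=l_{j-1}\le z_j\le z_{j+1}$ with $\deg v=3$. If
$z_{j+1}>l+z_j$, take a loop around $l$ at $v$ and a loop around $z_j$ at $u$,
joined by a path of length $z_{j+1}-l-z_j$. Otherwise join $u$ to $v$ by three
paths of the odd lengths $l+z_j-z_{j+1}$, $l+z_{j+1}-z_j$ and
$z_j+z_{j+1}-l$. \cqfd

\bigskip

{\em A cap over $3$.} Join two odd vertices $y,y'$ by a path, which will
consist of bridges. Close up their other edges in pairs into loops around
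faces from $X_3$, or else lead all of them to leaves of one fixed color. The
outer face is the node. The degree of this cap is odd if and only if $y$ and
$y'$ have different colors.

The degree can be made small, with $y$ and $y'$ taken from any of the
partitions $X_1,X_2$ for which $N_2\to\infty$. If $c<\infty$, take $y,y'$ small
and use faces $c$. If $c=\infty$, let $\omega$ be the number of ones in $X_1$
and $X_2$, and put $\sigma=\ell_3+\omega$. The sum of $x-2$ over $X_1$ and $X_2$
is $2\ell_3-4$, so their odd parts have sum $O(\sigma)$. We can thus take
$y,y'=o(\sigma)$. If $\omega\ge\sigma/2$, we use leaves. Otherwise we use the
$o(\ell_3)$ smallest faces, whose sum is $o(d)$.

{\em Making $d-r$ odd.} If $d$ is odd or $N_2(X_1)\to\infty$, it suffices to
choose the colors of $y$ and $y'$. Otherwise $N_2(X_3)\to\infty$. We then take
$y,y'$ white and add a cap from Lemma~\ref{parity}, whose parts we set aside
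first. This cap can be made small too. If $c<\infty$, use small odd parts and
faces $c$. If $c=\infty$, use small faces and an odd part of $X_2$ that is
$o(\ell_3)$. Such a part exists, because either $X_2$ has unboundedly many ones
or $\omega$ is bounded. The node over $1$ is odd, so $V_1$ will have a tail by
Lemma~\ref{node}.

{\em Making $d-r$ prime.} Let $D$ be the sum of the unused parts of $X_3$, so
that the node over $3$ is $e=D-(d-r)$. Lengthening the path between $y$ and $y'$
raises $r$ and $e$ by any even number and does not change $D$.

In the flat case $c=a_3\in\{3,4,6\}$. Let $B$ be a cycle with $2c$ edges.
Lengthen the path by a bounded amount so that $d-r$ is prime to $24\deg B$ and
not congruent to $D$ modulo $c$. Then apply Lemma~\ref{enlarge}. As $c$ does not
divide $e$, the list $V_3$ has a tail by Lemma~\ref{node}.

If the sequence is not flat, let $c^*$ be a most frequent unused part of $X_3$.
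Choose a prime $p=d-o(d)$ with $p\le d-r$, and with $p\le d-r-2\ell_3$ if
$c=\infty$. If $c^*\ge3$, we also require $p\not\equiv D\pmod{c^*}$. This is
possible because, for fixed $\gamma$, one class modulo $c^*$ contains a
proportion at most $\frac12+o(1)$ of the primes in
$[(1-2\gamma)d,(1-\gamma)d]$. For unbounded $c^*$ this follows from the
Brun--Titchmarsh inequality. Lengthen the path until $d-r=p$.

Suppose $V_3$ has no tail. By Proposition~\ref{one}, $c^*$ divides $e=D-p$, so
$c^*\le2$. If $c=\infty$, then $c^*\ell_3<e=o(p)$, which contradicts both (i) and
(ii). If $c<\infty$, then $c=c^*=2$, and Lemma~\ref{node} contradicts
$N_2(X_3)\to\infty$.

\subsection{The types $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$}

Let $\Gamma=A_4$, $S_4$ or $A_5$ be the corresponding group of rotations of the
round sphere $S$. The quotient map $\pi:S\to S/\Gamma$ has multiplicities $b_i$
over three points $w_i$.

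Suppose that unboundedly many parts of $X_j$ lie in a nonzero class $x$ modulo
$b_j$. Let $K$ be the conjugacy class of the rotations by $-2\pi x/b_j$ around
the preimages of $w_j$. By mixedness we can choose $j$ and $x$ so that $K$
generates $\Gamma$. For $A_4$ we use (a) with $q=3$, and may assume $j=2$. For
$S_4$ we use (a) with $q=2$, and get $j\in\{1,3\}$ and $x$ odd. For $A_5$ any
nontrivial class will do, and we use (b).

Fix $i$ and a preimage $y$ of $w_i$. The next lemma builds a spherical surface
with prescribed monodromy. Inserting lunes for this purpose is the grafting
familiar from projective structures~\cite{GKM}.

\begin{lemma}\label{star}
Let $n$ be fixed and large enough. Let $g\in\Gamma$ fix $y$ and lie in the coset
of $[\Gamma,\Gamma]$ that contains $K^n$. Then there is a cap over $i$ of small
degree, with a bridge, that uses $n$ parts of $X_j$ from the class $x$ and
otherwise only parts $b_1,b_2,b_3$. If $e$ is its node, $g$ is the rotation by
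$\pm2\pi e/b_i$ around $y$, with a sign independent of $g$.
\end{lemma}

\paragraph{Proof.} Let $K'$ be the set of elements of $K$ that move $y$. The
subgroup generated by $K'$ is normalized by $K'$ and by the stabilizer of $y$,
hence by $K$. So it is normal, contains $K$, and equals $\Gamma$. The high powers
of a generating set of a finite group are cosets of a normal subgroup with
cyclic quotient. So the high powers of $K'$ are whole cosets of
$[\Gamma,\Gamma]$.

We can therefore write $g=k_1\cdots k_n$ with $k_t\in K'$, starting with any fixed
word. Put $y_t=k_1\cdots k_t\,y$. Then $y_0=y_n=y$ and $y_t\ne y_{t-1}$. Also
$y_t=h_ty_{t-1}$, where $h_t\in K$ is the conjugate of $k_t$ by
$k_1\cdots k_{t-1}$, and $h_n\cdots h_1=g$. The point $y$ is the center of a face
of the dessin of $\pi$. Choose the initial word so that the $y_t$ visit the center
$y'$ of an adjacent face, and visit a third point both before and after $y'$.

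Label the vertices of an $n$-gon by the $y_t$ and draw the diagonal $yy'$.
Triangulate each half so that every triangle has three different labels. This is
possible for any polygon with at least three labels in which neighbors have
different labels. Indeed, if some label occurs once, draw all diagonals from it.
Otherwise cut off a vertex whose two neighbors differ, and use induction.

Realize each triangle as the round disc in $S$ lying to the left of the circle
through its three labels. Along each diagonal, join the two discs by inserting the
lune between their two circular arcs. Along $yy'$ insert two lunes, which meet
along an arc from $y$ to $y'$ that crosses a single edge of the dessin of $\pi$.

Choose small parts $x_1,\dots,x_n$ in the class $x$, and take $0<x<b_j$. Let $z_t$
be the preimage of $w_j$ around which $h_t$ rotates by $-2\pi x/b_j$. Take the
sector of angle $2\pi x/b_j$ with apex $z_t$ whose arc runs from $y_t$ to
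$y_{t-1}$, and join it to the $t$th side of the polygon by a lune. Along one of
its radii add a lune of angle $2\pi(x_t-x)/b_j$, which is a multiple of $2\pi$.
Then identify the two free radii by $h_t$.

The result is a sphere in which all the $y_t$ have become one point. The map $\pi$
on the pieces defines a branched covering of $S/\Gamma$. It has multiplicity $x_t$
at $z_t$ and some multiplicity $e$ at the common vertex, and elsewhere it is
locally the same as $\pi$. Going around the common vertex composes the
identifications $h_t$, so $g$ is the rotation by the total angle $2\pi e/b_i$, up to
a fixed sign. The edge crossed by the arc $yy'$ is a bridge. The degree is
proportional to the area, which is $O(n+\sum x_t)$. \cqfd

\paragraph{End of the proof of Theorem~\ref{main}.} To each prime $q$ dividing
$|\Gamma|$ we assign an index $i(q)$, and we impose a condition on $n$, as follows.
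$$
\begin{array}{c|c|c|c}
\Gamma & q=2 & q=3 & q=5\\ \hline
A_4 & i=1,\ \ 3\mid n & i=3,\ \ 3\nmid n & \\
S_4 & i=4-j,\ \ n\mbox{ odd} & i=2,\ \ n\mbox{ even} & \\
A_5 & i=1,\ \ 30\mid n & i=2,\ \ 30\mid n & i=3,\ \ 30\mid n
\end{array}
$$
The indices in each row are distinct, and $q$ divides $b_{i(q)}$. In each entry,
the choice of $n$ and $g$ in Lemma~\ref{star} gives a cap over $i(q)$ whose node has
any prescribed nonzero residue modulo $q$. Adding up the parts in each of its
partitions, we see that its degree is congruent to the node modulo $q$, and is
divisible by the other primes that divide $|\Gamma|$.

For $q=3$ take such a cap with degree congruent to neither $0$ nor $d$ modulo $3$.
For each other $q$ take one if and only if $q$ divides $d$. Then $d-r$ is prime to
$24|\Gamma|$. Apply Lemma~\ref{enlarge} to the first cap, with $B$ the dessin of
$\pi$, to make $d-r$ prime. Over each $i$ there is at most one node, and it is not
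divisible by $b_i$ if $a_i=b_i$. So all three lists have tails, by
Lemmas~\ref{easy}(1) and~\ref{node}, and Theorem~\ref{glue} realizes the passport.

We have now realized passports of the sequence of Proposition~\ref{reduce} in every
type. This contradiction proves the theorem. \cqfd

\end{document}
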